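\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}

\newcommand{\R}{\mathbb R}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\Da}{D_\alpha}
\newcommand{\bI}{\mathcal I}
\newcommand{\bK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Ent}{{\rm E}}
\newcommand{\dk}{\,\frac{dk}{k^{1+\alpha}}}

\title{Reverse chord isoperimetric inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sharp lower bounds for chord power integrals in terms of volume and surface area are established. They hold for all planar sets of finite perimeter and all orders greater than one, and for convex bodies in $\R^3$ and orders between two and three. It follows that in dimensions two and three, balls minimize every integer moment of the chord length among convex bodies of given mean chord length. The planar inequality shows that disks have the least energy per area in the liquid drop model for every Riesz exponent $0<\lambda<2$. A refinement proves the planar liquid drop conjecture for $0<\lambda\le 1$. Reverse chord Sobolev and chord entropy inequalities are also obtained.
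\end{abstract}

\maketitle

\section{Introduction}

The {\it chord isoperimetric inequality} states that for $\alpha\in(0,n)$, balls maximize the chord power integral
\[I_{\alpha+1}(K)=\int_{K\cap l\neq\emptyset}|K\cap l|^{\alpha+1}\,dl\]
among convex bodies $K\subset\rn$ of given volume (see \cite{Davy, Ren, Zh}). Here $dl$ is the Haar measure on lines, normalized so that $I_1(K)$ is the volume $|K|$. Write $S$ for surface area and $\omega_n$ for the volume of the unit ball $B^n$. Then $I_0(K)=\frac{\omega_{n-1}}{n\omega_n}S(K)$, and for $\alpha>0$,
\begin{equation}\label{chord-Riesz}
I_{\alpha+1}(K)=\frac{\alpha(\alpha+1)}{n\omega_n}\Da(K),\qquad\text{where}\quad \Da(E)=\int_E\int_E\frac{dx\,dy}{|x-y|^{n-\alpha}}.
\end{equation}
Ba\^eta and Cai \cite{BC} recently lifted this inequality to functions. They decompose both the function and the kernel into layers, and compare each layer with the corresponding layer for a ball.

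For $\alpha<n$, volume alone gives no lower bound on $I_{\alpha+1}$. The natural reverse problem also fixes the surface area. If $\ell$ denotes the length of the chord cut from $K$ by a random line meeting $K$, then
\[\frac{\Ex\,\ell^{\alpha+1}}{(\Ex\,\ell)^{\alpha+1}}=\frac{I_{\alpha+1}(K)\,I_0(K)^{\alpha}}{I_1(K)^{\alpha+1}}.\]
Jensen's inequality bounds this ratio below by $1$, a value that is never attained.
\vskip 5pt

\noindent{\bf The reverse chord isoperimetric problem:} Is the ratio smallest for balls? Equivalently, does
\begin{equation}\label{reverse}
\Da(E)\ge \tau_{n,\alpha}\frac{|E|^{1+\alpha}}{S(E)^{\alpha}}
\end{equation}
hold for all convex bodies $E\subset\rn$, with
\begin{equation}\label{tau}
\tau_{n,\alpha}=\frac{n^\alpha \Da(B^n)}{\omega_n}=\frac{n^{1+\alpha}2^{\alpha}\pi^{\frac{n-1}{2}}\Gamma(\frac{\alpha+1}{2})}{\alpha\,\Gamma(\frac{n+\alpha}{2}+1)}\ ?
\end{equation}

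The problem arose in the study of integer moments of chord length; see Davy \cite{Davy}, and Heinrich \cite{He}, who treated ellipsoids. For $n=3$ and $\alpha=1$ it asks whether the ball has the least relative variance of chord length, a quantity used in microdosimetry (see Kellerer \cite{Ke}).

For $\alpha\ge n$, balls minimize both $\Da$ and $S$ among measurable sets of given volume, so \eqref{reverse} is immediate. For $\alpha<n$ the two quantities compete. The main aim of this paper is to solve the problem completely in the plane, and for all integer orders in $\R^3$. In the plane no convexity is needed, and $S$ denotes the perimeter.

\begin{ThmA}
For $\alpha\in(0,2)$ and a set $E\subset\R^2$ of finite positive measure and finite perimeter,
\[\int_E\int_E\frac{dx\,dy}{|x-y|^{2-\alpha}}\ge\tau_{2,\alpha}\frac{|E|^{1+\alpha}}{S(E)^\alpha}.\]
Equality holds if and only if $E$ is a disk, up to a null set.
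\end{ThmA}

\begin{ThmB}
For $\alpha\in[1,2)$ and a convex body $K\subset\R^3$,
\[\int_K\int_K\frac{dx\,dy}{|x-y|^{3-\alpha}}\ge\tau_{3,\alpha}\frac{|K|^{1+\alpha}}{S(K)^\alpha}.\]
Equality holds if and only if $K$ is a ball.
\end{ThmB}

The case $\alpha=1$ of Theorem B reads $\Ex\,\ell^2\ge\frac98(\Ex\,\ell)^2$. Letting $\alpha\to2^-$ gives the inequality for the remaining integer order. That limiting case also follows from the recent work of Chodosh and Gianocca \cite{CG}; see Gao and Zhang \cite{GZ} for $\alpha$ close to $2$. For $\alpha\in(-1,0)$, sharp comparisons of $I_{\alpha+1}$ with the surface area alone were obtained in \cite{FI, LYYYZ} for $n=2$ and in \cite{FLZ} for $n=3$.

Inequality \eqref{reverse} is closely related to the {\it liquid drop model}. For $\lambda\in(0,2)$ and $\alpha=2-\lambda$, the energy of a planar set is
\[\cE_\lambda(E)=S(E)+\frac12\int_E\int_E\frac{dx\,dy}{|x-y|^{\lambda}}.\]
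Two areas play a special role:
\[m_0=\pi\Big(\frac{4\pi}{\alpha\Da(B^2)}\Big)^{\frac2{1+\alpha}},\qquad
m_*=\pi\Big(\frac{4\pi(\sqrt2-1)}{(1-2^{-\alpha/2})\Da(B^2)}\Big)^{\frac2{1+\alpha}}.\]
Among disks, the energy per area is least at area $m_0$. At area $m_*$, one disk has the same energy as two infinitely distant disks of half the area. The liquid drop conjecture (see \cite{CP, FN}) asserts that disks minimize $\cE_\lambda$ at each area $m\le m_*$, and that there is no minimizer for $m>m_*$. The related problem of minimizing the energy per volume over all sets was studied by Frank and Lieb \cite{FL}.

Kn\"upfer and Muratov \cite{KM} proved the planar conjecture for sufficiently small $\lambda$, and Muratov and Zaleski \cite{MZ} gave an explicit small range. The case $\lambda=1$ was settled very recently in \cite{G2}, following the solution of the Coulomb problem in $\R^3$ in \cite{CG}. For those exponents, these works also yield Theorem A. We prove the following.

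\begin{ThmC}
Let $\lambda\in(0,2)$.
\begin{itemize}
\item[(i)] The minimizers of $\cE_\lambda(E)/|E|$ among planar sets of finite positive measure are exactly the disks of area $m_0$. For $m\le m_0$, the minimizers of $\cE_\lambda$ at area $m$ are exactly the disks.
\item[(ii)] Suppose $\lambda\le1$. For $m\le m_*$, the minimizers of $\cE_\lambda$ at area $m$ are exactly the disks. For $m>m_*$, there is no minimizer.
\end{itemize}
\end{ThmC}

Our proofs decompose the kernel into layers, as do those of \cite{BC}. There, the layers of the kernel are characteristic functions of balls, and the Riesz rearrangement inequality bounds each layer from above. We use resolvent kernels as layers instead, since their energies can be bounded from {\it below} by test functions. The level sets of our test functions are parallel sets, and Steiner-type inequalities take the place of rearrangement. Such test functions go back to Makai \cite{Ma}, P\'olya \cite{Po}, and Payne and Weinberger \cite{PW}. The comparison with the ball has no fixed sign in a single layer. The sign appears after summing over the layers, through an inversion symmetry proved in Section \ref{ball}.

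Theorems A and B are proved in Section \ref{main}, and Theorem C in Section \ref{drop}. Section \ref{sobolev} contains the functional and endpoint forms. We do not settle \eqref{reverse} for $n\ge4$, or for $n=3$ and $\alpha\in(0,1)\cup(2,3)$, and we do not determine the threshold in Theorem C(ii) for $\lambda\in(1,2)$.

\section{Preliminaries}

We recall the required facts about planar sets, parallel sets and resolvent kernels. We refer to Schneider \cite{Sch} for convex bodies and to \cite[Chapter 10]{NIST} for the modified Bessel functions, which we denote by $\bI_\nu$ and $\bK_\nu$. From now on $n\in\{2,3\}$ and $\alpha\in(0,2)$, and sets that differ by a null set are identified.

\subsection{Planar sets of finite perimeter}\label{planar}\hspace{\fill}

A set $E$ of finite perimeter is {\it indecomposable} if it has no partition into two sets $E_1,E_2$ of positive measure with $S(E)=S(E_1)+S(E_2)$. By a {\it Jordan domain} we mean the bounded component of the complement of a rectifiable Jordan curve. Its perimeter is the length of the curve.

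\begin{thm}[{\cite[Theorem 1 and Corollary 1]{ACMM}}]\label{acmm}
Let $E\subset\R^2$ have finite positive measure and finite perimeter. Then $E$ is a disjoint union of at most countably many indecomposable sets $E_i$ of positive measure, with $S(E)=\sum_iS(E_i)$.

If $E$ is indecomposable, there are a Jordan domain $F$ and at most countably many disjoint Jordan domains $H_j\subset F$ such that
\[E=F\setminus\bigcup_jH_j,\qquad S(E)=S(F)+\sum_jS(H_j).\]
\end{thm}

\subsection{Parallel sets}\label{parallel}\hspace{\fill}

Let $d_F$ denote the signed distance to $\partial F$, negative inside $F$. For a Jordan domain $F$ of perimeter $L$ and $s>0$, the inequalities of Sz.-Nagy \cite{SN} state that
\[|\{0<d_F<s\}|\le\int_0^s(L+2\pi t)\,dt,\qquad |\{-s<d_F<0\}|\le\int_0^s(L-2\pi t)_+\,dt.\]
The rectifiable case follows from the smooth case by Fatou's lemma. Indeed, the images of concentric circles under a Riemann map of $F$ converge uniformly to $\partial F$ and have length at most $L$.

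Let $\zeta:(0,\infty)\to[0,\infty)$ be non-increasing. The layer cake formula then gives
\begin{align}
\int_{\R^2\setminus F}\zeta(d_F(x))\,dx&\le\int_0^\infty\zeta(t)(L+2\pi t)\,dt,\label{outer}\\
\int_{F}\zeta(-d_F(x))\,dx&\le\int_0^{L/2\pi}\zeta(t)(L-2\pi t)\,dt.\label{inner}
\end{align}

For a convex body $K\subset\R^3$ with inradius $r_K$, let $K_t=\{d_K\le t\}$. By the coarea formula, $t\mapsto|K_t|$ is locally Lipschitz, with derivative $S(K_t)$ for almost all $t>-r_K$. Since $d_K$ is convex, $K_{(1-s)t_0+st_1}\supset(1-s)K_{t_0}+sK_{t_1}$ for $s\in[0,1]$. The Brunn--Minkowski inequality for surface area \cite[Theorem 7.4.5]{Sch} therefore shows that $t\mapsto S(K_t)^{1/2}$ is concave on $(-r_K,\infty)$.

\subsection{Resolvent kernels}\hspace{\fill}

For $k>0$, let $G_k$ be the kernel of $(1-k^{-2}\Delta)^{-1}$ on $\rn$. Thus $G_k(x)=k^2\bK_0(k|x|)/(2\pi)$ for $n=2$, and $G_k(x)=k^2e^{-k|x|}/(4\pi|x|)$ for $n=3$. By scaling,
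\[\int_0^\infty G_k(x)\dk=\kappa\,|x|^{\alpha-n}\]
with a constant $\kappa=\kappa(n,\alpha)\in(0,\infty)$. For $n=2$ we have $\kappa=2^{-\alpha}\Gamma(1-\frac\alpha2)^2/(2\pi)$.

For a set $E$ of finite measure, define
\begin{equation}\label{Y}
Y_k(E)=\min_{\psi\in H^1(\rn)}\int_{\rn}\Big((\psi-1_E)^2+k^{-2}|\nabla\psi|^2\Big)dx.
\end{equation}
The minimizer is $G_k*1_E$, and $|E|-Y_k(E)=\int_E\int_EG_k(x-y)\,dx\,dy$. Hence
\begin{equation}\label{layers}
\kappa\,\Da(E)=\int_0^\infty\big(|E|-Y_k(E)\big)\dk.
\end{equation}

\section{The potential of the ball}\label{ball}

In this section we study the minimizer in \eqref{Y} for the unit ball, which will serve as the profile of our test functions.

Write $G_k*1_{B^n}(x)=\phi_k(|x|)$, and set $\nu=n/2$ and $g_k=-\phi_k'/k$. The function $\phi_k$ is the bounded $C^1$ solution of
\begin{equation}\label{ode}
\phi_k''+\frac{n-1}{r}\phi_k'=k^2\big(\phi_k-1_{[0,1)}\big),\qquad r\ne1.
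\end{equation}
The Wronskian relation $k(\bI_{\nu-1}\bK_\nu+\bI_\nu\bK_{\nu-1})(k)=1$ shows that
\begin{equation}\label{profile}
\begin{aligned}
1-\phi_k(r)&=k\bK_\nu(k)\,r^{1-\nu}\bI_{\nu-1}(kr),& g_k(r)&=k\bK_\nu(k)\,r^{1-\nu}\bI_\nu(kr),&& r\le1,\\
\phi_k(r)&=k\bI_\nu(k)\,r^{1-\nu}\bK_{\nu-1}(kr),& g_k(r)&=k\bI_\nu(k)\,r^{1-\nu}\bK_\nu(kr),&& r\ge1.
\end{aligned}
\end{equation}
Consequently, the energy density
\[e_k=\big(\phi_k-1_{[0,1)}\big)^2+g_k^2\]
satisfies $e_k'>0$ on $(0,1)$ and $e_k'<0$ on $(1,\infty)$, and it decays exponentially. Note that $Y_k(B^n)=n\omega_n\int_0^\infty e_k(r)r^{n-1}dr$.

The first lemma expresses integrals of $e_k$ through $g_k$ alone.

\begin{lem}\label{parts}
Let $W:[0,\infty)\to\R$ be locally Lipschitz, with $W(1)=0$ and $W'$ of polynomial growth. Then
\[e_k(0)W(0)+\int_0^\infty e_kW'\,dr=-\int_0^\infty e_k'W\,dr=2\int_0^\infty g_k^2\Big(W'-\frac{n-1}{r}W\Big)dr,\]
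where $e_k'$ is the classical derivative on $(0,1)\cup(1,\infty)$.
\end{lem}

\begin{proof}
Integration by parts gives the first equality, because $W(1)=0$ removes the jump of $e_k$. By \eqref{ode}, we have $(e_k-2g_k^2)'=2(n-1)g_k^2/r$ for $r\neq1$. Since $g_k$ is continuous and $g_k(0)=0$, a second integration by parts gives the other equality.
\end{proof}

We now sum over the layers, and define
\[b(r)=\int_0^\infty g_k(r)^2\dk,\qquad r>0.\]

\begin{lem}\label{weight}
The function $b(r)/r^2$ is increasing on $(0,1]$, and
\begin{equation}\label{inversion}
b(1/r)=r^{2n-2-\alpha}\,b(r),\qquad 0<r<1.
\end{equation}
Moreover,
\begin{equation}\label{virial}
2n\omega_n\int_0^\infty b(r)r^{n-1}dr=\alpha\kappa\,\Da(B^n).
\end{equation}
\end{lem}

\begin{proof}
The monotonicity follows from \eqref{profile}, since $z^{-\nu}\bI_\nu(z)$ is increasing. Formula \eqref{profile} also gives $g_{kr}(1/r)=r^{n-1}g_k(r)$ for $r<1$. Replacing $k$ by $kr$ in the integral for $b(1/r)$ yields \eqref{inversion}.

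The Fourier multiplier of $G_k$ is $k^2/(k^2+|\xi|^2)$, so Plancherel's theorem gives
\[k\frac{d}{dk}\big(\omega_n-Y_k(B^n)\big)=2k^{-2}\int_{\rn}|\nabla (G_k*1_{B^n})|^2dx=2n\omega_n\int_0^\infty g_k^2\,r^{n-1}dr.\]
Also $\omega_n-Y_k(B^n)\to0$ as $k\to0^+$. Integrating against $k^{-1-\alpha}dk$, we obtain \eqref{virial} from Tonelli's theorem and \eqref{layers}.
\end{proof}

For $n=2$, we need three more quantities:
\begin{gather}
a_k=\int_0^1\big(e_k(r)-e_k(0)\big)dr+\int_1^\infty e_k(r)\,dr,\label{ak}\\
\theta=\frac{2\pi}{\kappa\Da(B^2)}\int_0^\infty a_k\dk,\qquad
\mu=\frac{\pi}{\kappa\Da(B^2)}\int_0^\infty\big(1-e_k(0)\big)\dk.\nonumber
\end{gather}

\begin{lem}\label{constants}
For $n=2$ and $\alpha\in(0,2)$,
\[2\mu=2+\alpha+\theta,\qquad 0<\theta<\alpha,\qquad \theta\le\Big(\frac{\pi^2}{8}-1\Big)(2+\alpha).\]
\end{lem}

\begin{proof}
Lemma \ref{parts}, applied to $W=r-1$ and to $W=r^2-1$, gives
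\[a_k=2\int_0^\infty g_k^2\,\frac{dr}r,\qquad \frac{Y_k(B^2)}{\pi}-e_k(0)=a_k+2\int_0^\infty g_k^2\,r\,dr.\]
We integrate both identities against $k^{-1-\alpha}dk$ and use \eqref{layers} and \eqref{virial}. The second becomes $\mu-1=(\theta+\alpha)/2$. The first becomes
\[\frac\theta\alpha=\int_0^\infty b(r)\frac{dr}r\Big/\int_0^\infty b(r)\,r\,dr.\]
By \eqref{inversion},
\[\int_0^\infty b(r)\Big(r-\frac1r\Big)dr=\int_0^1b(r)\,(r^{-\alpha}-1)\Big(\frac1r-r\Big)dr>0,\]
so that $0<\theta<\alpha$.

For the last bound we compute $\mu$. We have $e_k(0)=k^2\bK_1(k)^2$, whose derivative in $k$ is $k^2(\bK_0^2)'(k)$. Two integrations by parts give
\[\int_0^\infty\big(1-e_k(0)\big)\dk=\frac{2-\alpha}{\alpha}\int_0^\infty k^{1-\alpha}\bK_0(k)^2dk=\frac{2-\alpha}{\alpha}\cdot\frac{\sqrt\pi\,\Gamma(1-\frac\alpha2)^3}{4\,\Gamma(\frac{3-\alpha}2)}.\]
Put $t=\alpha-1$. By \eqref{tau} and the reflection formula,
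\[2\mu=\frac{\pi\,\Gamma(2-\frac\alpha2)\Gamma(2+\frac\alpha2)}{\Gamma(\frac{3-\alpha}2)\Gamma(\frac{1+\alpha}2)}=\frac{\pi^2}{8}(2+\alpha)(1-t^2)\frac{\tan(\pi t/2)}{\pi t/2}.\]
The product formulas for sine and cosine show that
\[(1-t^2)\frac{\tan(\pi t/2)}{\pi t/2}=\prod_{j\ge1}\frac{1-t^2/(2j)^2}{1-t^2/(2j+1)^2}\le1.\]
Since $\theta=2\mu-(2+\alpha)$, the bound follows.
\end{proof}

\section{Reverse chord isoperimetric inequalities}\label{main}

\subsection{The planar case}\hspace{\fill}

Let $n=2$. We first bound $Y_k(E)$ for a fixed $k>0$, treating the boundary curves of $E$ one at a time.

Put $h=\phi_k(0)\in(0,1)$, so that $e_k(0)=(1-h)^2$, and let
\[Q(s)=(1-s)^2-(1-h)^2,\qquad 0\le s\le h.\]
Note that $Q(s)\ge(h-s)^2$. For a measurable set $A$ and a Lipschitz function $\psi:\R^2\to[0,h]$, define
\[\cN(A,\psi)=\int_AQ(\psi)\,dx+\int_{\R^2\setminus A}\psi^2dx+k^{-2}\int_{\R^2}|\nabla\psi|^2dx.\]
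If $|E|<\infty$, then \eqref{Y} gives
\begin{equation}\label{YN}
Y_k(E)\le e_k(0)|E|+\cN(E,\psi).
\end{equation}

Suppose that all but finitely many of the functions $\psi_j$ are identically $h$. Then
\begin{equation}\label{subadd}
\cN\Big(\bigcap_jA_j,\ \min_j\psi_j\Big)\le\sum_j\cN(A_j,\psi_j).
\end{equation}
Indeed, let $\psi=\min_j\psi_j$. Then $|\nabla\psi|^2\le\sum_j|\nabla\psi_j|^2$ almost everywhere. On $\bigcap_jA_j$ we have $Q(\psi)\le\sum_jQ(\psi_j)$. Any other point lies outside some $A_j$, and there $\psi^2\le\psi_j^2$.

The next lemma shows that a hole costs at most $a_k$ per unit of perimeter. Its proof uses the optimal one-dimensional transition profile, as in Modica and Mortola \cite{MM}.

\begin{lem}\label{hole}
For every Jordan domain $H$, there is a Lipschitz function $\psi:\R^2\to[0,h]$ with
\[\cN(\R^2\setminus H,\psi)\le a_kS(H).\]
If $kS(H)\le2\pi$, one can take $\psi\equiv h$.
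\end{lem}

\begin{proof}
Let
\[\bar a=\frac2k\int_0^h\min\big\{s,\sqrt{Q(s)}\big\}\,ds.\]
Both integrands in \eqref{ak} are at least $\frac2k\min\{\phi_k,\sqrt{Q(\phi_k)}\}\,|\phi_k'|$. Hence
\[a_k\ge\bar a\ge\frac2k\int_0^h\min\{s,h-s\}\,ds=\frac{h^2}{2k}.\]
Write $S(H)=2\pi\rho$. If $k\rho\le1$, the isoperimetric inequality gives
\[\cN(\R^2\setminus H,h)=h^2|H|\le\pi\rho^2h^2\le2\pi\rho\,a_k.\]

Now let $k\rho>1$. Let $s_0\in(0,h)$ be the solution of $s_0^2=Q(s_0)$, so that
\[\bar a=\frac{s_0^2}{k}+\frac2k\int_{s_0}^h\sqrt{Q(s)}\,ds.\]
For $t\ge0$ define $\eta(t)=1-(1-h)\cosh(k(t_0-t)_+)$, with $t_0>0$ chosen so that $\eta(0)=s_0$. Then
\[\frac{\eta'(t)}k=\sqrt{Q(\eta(t))}=(1-h)\sinh\big(k(t_0-t)_+\big)\le s_0e^{-kt}.\]
Put $T=\rho-1/k$, and set
\[\psi=\eta(d_H)\quad\text{outside }H,\qquad \psi=s_0\exp\big(-k\min\{-d_H,T\}\big)\quad\text{in }H.\]
On each side of $\partial H$, the integrand of $\cN$ is a non-increasing function of $|d_H|$. By \eqref{outer}, the contribution of $\R^2\setminus H$ is at most
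\[2\pi\int_0^\infty2Q(\eta(t))(\rho+t)\,dt\le2\pi\Big(\frac{2\rho}k\int_{s_0}^h\sqrt{Q(s)}\,ds+\frac{s_0^2}{2k^2}\Big).\]
By \eqref{inner}, the contribution of $H$ is at most
\[2\pi s_0^2\Big(\int_0^T2e^{-2kt}(\rho-t)\,dt+\frac{e^{-2kT}}{2k^2}\Big)=2\pi\Big(\frac{\rho s_0^2}k-\frac{s_0^2}{2k^2}\Big).\]
These two bounds add up to $2\pi\rho\,\bar a\le a_kS(H)$.
\end{proof}

\begin{prop}\label{linear}
Let $E\subset\R^2$ be indecomposable with $\pi\le|E|<\infty$. Then
\[\frac{\Da(E)}{\Da(B^2)}\ge1+\mu\Big(\frac{|E|}\pi-1\Big)-\theta\Big(\frac{S(E)}{2\pi}-1\Big).\]
\end{prop}

\begin{proof}
Write $E=F\setminus\bigcup_jH_j$ as in Theorem \ref{acmm}, and let $L=S(F)$. Since $|F|\ge\pi$, we have $L\ge2\pi$. Take $\psi_F=\phi_k((1+d_F)_+)$. The monotonicity of $e_k$, together with \eqref{outer} and \eqref{inner}, gives
\begin{align*}
\cN(F,\psi_F)&\le\int_0^1\big(e_k(1-t)-e_k(0)\big)(L-2\pi t)\,dt+\int_0^\infty e_k(1+t)(L+2\pi t)\,dt\\
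&=Y_k(B^2)-\pi e_k(0)+a_k(L-2\pi).
\end{align*}
Only finitely many holes satisfy $kS(H_j)>2\pi$. We may therefore combine \eqref{YN}, \eqref{subadd} and Lemma \ref{hole} to get
\[Y_k(E)\le Y_k(B^2)+e_k(0)(|E|-\pi)+a_k(S(E)-2\pi).\]
Equivalently,
\[|E|-Y_k(E)\ge\pi-Y_k(B^2)+(1-e_k(0))(|E|-\pi)-a_k(S(E)-2\pi).\]
It remains to integrate against $k^{-1-\alpha}dk$ and apply \eqref{layers}.
\end{proof}

Let $E^\star$ be the centered disk with the same area as $E$. The ratios
\begin{equation}\label{pq}
p=\frac{S(E)}{S(E^\star)},\qquad q=\frac{\Da(E)}{\Da(E^\star)}
\end{equation}
are invariant under dilations, and $p\ge1$ with equality only for disks. In this notation, Theorem A asserts that $p^\alpha q\ge1$.

\begin{cor}\label{two}
For an indecomposable set $E\subset\R^2$ of finite positive measure,
\begin{align}
q&\ge1-\theta(p-1),\label{near}\\
p^\alpha q&\ge1+\frac{\alpha-\theta}2\big(1-p^{-2}\big).\label{far}
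\end{align}
\end{cor}

\begin{proof}
For \eqref{near}, dilate $E$ so that $|E|=\pi$ and apply Proposition \ref{linear}. For \eqref{far}, dilate it so that $|E|=\pi p^2$. Then $S(E)=2\pi p^2$, and Proposition \ref{linear} gives
\[p^{2+\alpha}q\ge1+(\mu-\theta)(p^2-1).\]
By Lemma \ref{constants}, $\mu-\theta=1+(\alpha-\theta)/2$.
\end{proof}

\begin{proof}[Proof of Theorem A]
For indecomposable sets, the inequality and its equality case follow from \eqref{far}, because $\theta<\alpha$. In general, let $E_i$ be the components given by Theorem \ref{acmm}. By H\"older's inequality,
\[\Da(E)\ge\sum_i\Da(E_i)\ge\tau_{2,\alpha}\sum_i\frac{|E_i|^{1+\alpha}}{S(E_i)^\alpha}\ge\tau_{2,\alpha}\frac{|E|^{1+\alpha}}{S(E)^\alpha}.\]
The first inequality is strict if there is more than one component.
\end{proof}

\subsection{The three-dimensional case}\hspace{\fill}

Let $n=3$ and $\alpha\in[1,2)$. We compare a convex body with a spherical shell, in the spirit of \cite{PW}. The comparison requires that the weight $b(r)/r^2$ does not vary too much on $(0,1]$.

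\begin{lem}\label{oscillation}
There is a constant $c>0$ such that $c\,r^2\le b(r)\le\frac{12}5\,c\,r^2$ for $r\in(0,1]$.
\end{lem}

\begin{proof}
By \eqref{profile}, $g_k(r)/r$ increases on $(0,1]$ from $g_k'(0)$ to $g_k(1)$, where
\[g_k'(0)=\frac{k(1+k)e^{-k}}3,\qquad g_k(1)=\frac{k^2-1+(1+k)^2e^{-2k}}{2k^2}.\]
Take $c=\int_0^\infty g_k'(0)^2k^{-1-\alpha}dk$. We must show that $b(1)/c\le12/5$.

The quotient $g_k(1)/g_k'(0)$ is a constant multiple of $k^{-3/2}\bI_{3/2}(k)$, and so increases with $k$. The number $b(1)/c$ is the mean of its square with respect to the weight $g_k'(0)^2k^{-1-\alpha}$. Since $k^{1-\alpha}$ is non-increasing, Chebyshev's integral inequality shows that this mean is at most its value for $\alpha=1$.

Let $\alpha=1$. Then $c=\frac19\int_0^\infty(1+k)^2e^{-2k}dk=\frac5{36}$. The formula for $g_k(1)$ shows that $g_k(1)\le\frac12$, while \eqref{ode} gives $g_k(1)=k\int_0^1(1-\phi_k)r^2dr\le\frac k3$. Thus
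\[b(1)\le\int_0^\infty\min\Big\{\frac19,\frac1{4k^2}\Big\}dk=\frac13=\frac{12}5\,c.\qedhere\]
\end{proof}

For $\beta\in(0,1]$ and $r\ge0$, define
\[V_\beta(r)=\big(1+3(r-1)+3\beta(r-1)^2+\beta^2(r-1)^3\big)_+.\]
This is the normalized volume function of a shell with outer radius $1/\beta$. In particular, $V_1(r)=r^3$.

\begin{lem}\label{shell}
Let $\beta\in(0,1)$ and $U(r)=rV_\beta'(r)-2V_\beta(r)-r^3$. Then
\[\int_0^\infty b(r)U(r)\frac{dr}r<0,\]
and the integral converges absolutely.
\end{lem}

\begin{proof}
Write $\varepsilon=1-\beta=a^3$, and put
\[u_0=\frac1{1+a+a^2},\qquad r_0=1-u_0=a(1+a)u_0.\]
Since $\beta V_\beta(r)=((1+\beta(r-1))^3-a^3)_+$, the function $V_\beta$ vanishes exactly on $[0,r_0]$. Hence $U(r)=-r^3$ for $r<r_0$. For $r=1+t>r_0$, a direct calculation gives
\begin{equation}\label{U}
U(r)=-\varepsilon\big(6t+(1+\beta)(3t^2+t^3)\big).
\end{equation}
Thus $U(r)/r^3$ is bounded, and absolute convergence follows from \eqref{virial}.

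Let $r\in(0,1)$ and $u=1-r$. By \eqref{U} and the identity $1-r^3=3ur^2+3u^2r+u^3$,
\begin{equation}\label{Uout}
r^3U(1/r)=-\varepsilon\big(6ur^2+(1+\beta)(3u^2r+u^3)\big)\le-\varepsilon(1-r^3).
\end{equation}
Set $\Phi(r)=U(r)+r^3U(1/r)$. Since $U(1/r)<0$ and $\alpha\ge1$, the symmetry \eqref{inversion} yields
\[\int_0^\infty b\,U\frac{dr}r=\int_0^1b(r)\big(U(r)+r^{4-\alpha}U(1/r)\big)\frac{dr}r\le\int_0^1b\,\Phi\,\frac{dr}r.\]
From \eqref{U} and \eqref{Uout} we obtain
\[\Phi(r)\le-\varepsilon\quad\text{on }(0,r_0),\qquad \Phi(r)=3\varepsilon^2(1-r)^2(1+r)\quad\text{on }(r_0,1).\]
Note that $r_0^2\ge4a^3u_0^2=4\varepsilon u_0^2$, and that $r(1-r^2)\le\frac25$ on $(0,1)$. Lemma \ref{oscillation} now gives
\[\int_0^1b\,\Phi\,\frac{dr}r\le-\frac{c\,\varepsilon r_0^2}2+\frac{12}5\,c\cdot3\varepsilon^2\cdot\frac25\int_{r_0}^1(1-r)\,dr\le c\,\varepsilon^2u_0^2\Big(-2+\frac{36}{25}\Big)<0.\qedhere\]
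\end{proof}

\begin{proof}[Proof of Theorem B]
After a dilation we may assume that $S(K)=3|K|$. The inequality then reads $\Da(K)/|K|\ge\Da(B^3)/\omega_3$.

Let $V(r)=|K_{r-1}|/|K|$ for $r\ge0$. By Section \ref{parallel}, the function $(S(K_t)/S(K))^{1/2}$ is concave. It is also unbounded, so a supporting line at $t=0$ has slope $\beta>0$. Thus
\[V'(1+t)\le3(1+\beta t)_+^2\qquad\text{for almost all }t.\]
The same bound for $S(K_t)$ gives
\[1=\frac1{|K|}\int_{-r_K}^0S(K_t)\,dt\le\int_{-1/\beta}^03(1+\beta t)^2dt=\frac1\beta,\]
so $\beta\le1$. Integrating the bound for $V'$ from $r=1$ in both directions, we find
\[V\ge V_\beta\quad\text{on }[0,1],\qquad V\le V_\beta\quad\text{on }[1,\infty).\]
In view of the sign of $e_k'$, it follows that
\begin{equation}\label{Rk}
R_k:=\int_0^\infty e_k'\,(V-V_\beta)\,dr\ge0,
\end{equation}
with equality only if $V=V_\beta$.

We use $\psi=\phi_k((1+d_K)_+)$ in \eqref{Y}. Decomposing the integral along the level sets of $d_K$ gives
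\[\frac{Y_k(K)}{|K|}\le e_k(0)V(0)+\int_0^\infty e_kV'\,dr.\]
With $V_1$ in place of $V$, the right-hand side equals $Y_k(B^3)/\omega_3$. Lemma \ref{parts}, applied to $V-V_\beta$ and to $V_\beta-V_1$, therefore yields
\[\frac{Y_k(K)}{|K|}-\frac{Y_k(B^3)}{\omega_3}\le-R_k+2\int_0^\infty g_k^2\,U\,\frac{dr}r.\]
Here $U$ is as in Lemma \ref{shell}, and $U=0$ if $\beta=1$. By \eqref{layers} and Fubini's theorem,
\[\kappa\Big(\frac{\Da(K)}{|K|}-\frac{\Da(B^3)}{\omega_3}\Big)\ge\int_0^\infty R_k\dk-2\int_0^\infty b\,U\,\frac{dr}r.\]
The right-hand side is non-negative by \eqref{Rk} and Lemma \ref{shell}.

If equality holds, then $\beta=1$ and $V(r)=r^3$. Letting $r\to\infty$ shows that $|K|=\omega_3$, and hence $S(K)=3\omega_3$. By the equality case of the isoperimetric inequality, $K$ is a ball. Conversely, balls give equality by \eqref{tau}.
\end{proof}

\section{Applications to liquid drops}\label{drop}

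This section contains the proof of Theorem C. Let $n=2$ and $\alpha=2-\lambda$, and let $J(m)$ be the infimum of $\cE_\lambda$ over sets of area $m$. Truncating competitors and moving them far apart gives the standard inequality
\begin{equation}\label{J}
J(m_1+m_2)\le J(m_1)+J(m_2).
\end{equation}
We also need the following existence result.

\begin{thm}[{Frank and Nam \cite[Theorem 1]{FN}}]\label{exist}
For $\lambda\in(0,2)$ and $0<m\le m_*$, the infimum $J(m)$ is attained.
\end{thm}

The main step uses both estimates of Corollary \ref{two}.

\begin{lem}\label{beat}
Let $\lambda\in(0,1]$, and let $E$ be an indecomposable set of finite positive measure that is not a disk. Then $\cE_\lambda(E)>J(|E|)$.
\end{lem}

\begin{proof}
Let $p>1$ and $q$ be as in \eqref{pq}, so that $\cE_\lambda(E)=p\,S(E^\star)+\frac q2\Da(E^\star)$. Applying \eqref{J} to $N$ equal disks gives
\[J(|E|)\le N^{1/2}S(E^\star)+\tfrac12N^{-\alpha/2}\Da(E^\star),\qquad N=1,2,\dots\]
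Choose $N$ with $\sqrt N<p\le\sqrt{N+1}$. Let $X$ be a random variable with values in $\{\sqrt N,\sqrt{N+1}\}$ and mean $p$. Averaging the bounds for $N$ and $N+1$, we get
\[J(|E|)\le p\,S(E^\star)+\tfrac12\,\Ex X^{-\alpha}\,\Da(E^\star).\]
It therefore suffices to show that $q>\Ex X^{-\alpha}$. Recall that $\alpha\in[1,2)$, and that $\theta\le0.234(2+\alpha)$ by Lemma \ref{constants}.

First let $N=1$. Then
\[\Ex X^{-\alpha}=1-\theta_*(p-1),\qquad\text{where}\quad\theta_*=\frac{1-2^{-\alpha/2}}{\sqrt2-1}.\]
As a function of $\alpha$, the number $\theta_*$ is concave. It exceeds $0.707$ at $\alpha=1$ and $1.2$ at $\alpha=2$, where $0.234(2+\alpha)$ equals $0.702$ and $0.936$. Hence $\theta<\theta_*$, and the claim follows from \eqref{near}.

Now let $N\ge2$. By Jensen's inequality,
\[p^\alpha\,\Ex X^{-\alpha}\le\big(\Ex X^2\,\Ex X^{-2}\big)^{\alpha/2}\le1+\frac1{4N(N+1)}\le\frac{25}{24}.\]
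On the other hand, $p^2\ge2$ and $\alpha-\theta\ge0.298$. So \eqref{far} gives $p^\alpha q\ge1.07>\frac{25}{24}$.
\end{proof}

\begin{proof}[Proof of Theorem C]
(i) Let $s=S(E)/|E|$. By Theorem A,
\[\frac{\cE_\lambda(E)}{|E|}\ge s+\frac{\tau_{2,\alpha}}2s^{-\alpha},\]
with equality exactly for disks. The right-hand side has a unique minimum, at $s^{1+\alpha}=\alpha\tau_{2,\alpha}/2$. This is the value of $s$ for a disk of area $m_0$.

If $|E|=m\le m_0$, then $w=\Da(E^\star)/(2S(E^\star))$ satisfies $\alpha w=(m/m_0)^{(1+\alpha)/2}\le1$. Theorem A gives
\[\frac{\cE_\lambda(E)}{S(E^\star)}\ge p+wp^{-\alpha}\ge1+w=\frac{\cE_\lambda(E^\star)}{S(E^\star)},\]
and the second inequality is strict unless $p=1$.

(ii) Every minimizer $E$ is indecomposable. Otherwise it splits into sets $E_1,E_2$ with $\cE_\lambda(E)>\cE_\lambda(E_1)+\cE_\lambda(E_2)$, contrary to \eqref{J}. By Lemma \ref{beat}, every minimizer is therefore a disk. For $m\le m_*$, a minimizer exists by Theorem \ref{exist}. For $m>m_*$, the energy of a disk exceeds $2J(m/2)\ge J(m)$, so there is no minimizer.
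\end{proof}

\section{Reverse chord Sobolev and entropy inequalities}\label{sobolev}

We conclude with reverse forms of the chord Sobolev inequality of \cite{BC} and of the chord entropy inequality. The lifting through the kernel $\min\{f(x),f(y)\}$ is the one introduced in \cite{BC}. We write $\|Df\|$ for the total variation of $f\in BV(\rn)$.

\begin{cor}
Let $f\in BV(\rn)$ be non-negative and non-zero. Suppose that $n=2$ and $\alpha\in(0,2)$, or that $n=3$, $\alpha\in[1,2)$ and $f$ is log-concave. Then
\[\int_{\rn}\int_{\rn}\frac{\min\{f(x),f(y)\}}{|x-y|^{n-\alpha}}\,dx\,dy\ge\tau_{n,\alpha}\frac{\|f\|_1^{1+\alpha}}{\|Df\|^{\alpha}}.\]
Equality holds exactly when $f=c\,1_B$ for some $c>0$ and some ball $B$.
\end{cor}

\begin{proof}
Let $E_t=\{f\ge t\}$ for $0<t<\|f\|_\infty$. By the layer cake formula, the left-hand side equals $\int\Da(E_t)\,dt$. Theorems A and B and H\"older's inequality give
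\[\int\Da(E_t)\,dt\ge\tau_{n,\alpha}\int\frac{|E_t|^{1+\alpha}}{S(E_t)^\alpha}\,dt\ge\tau_{n,\alpha}\frac{\big(\int|E_t|\,dt\big)^{1+\alpha}}{\big(\int S(E_t)\,dt\big)^\alpha}.\]
The coarea formula now yields the inequality. Equality holds if and only if almost every $E_t$ is a ball and $|E_t|/S(E_t)$ is almost everywhere constant. These balls are nested and have the same radius, so they coincide.
\end{proof}

At $\alpha=0$, inequality \eqref{reverse} becomes an identity when written in terms of $I_{\alpha+1}$. Its first-order term involves the chord entropy
\[\Ent_1(K)=-\frac1{|K|}\int_{K\cap l\ne\emptyset}|K\cap l|\log|K\cap l|\,dl,\]
for which a sharp lower bound in terms of volume is known (see Xu \cite{Xu} and Zhang \cite{Zh}). In the plane we obtain a sharp upper bound.

\begin{cor}
For a convex body $K\subset\R^2$,
\[\Ent_1(K)\le\Ent_1(B^2)+\log\frac{S(K)}{2|K|},\]
with equality for disks.
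\end{cor}

\begin{proof}
By Theorem A and \eqref{chord-Riesz},
\[\frac{I_{\alpha+1}(K)}{|K|}\ge\frac{I_{\alpha+1}(B^2)}{\pi}\Big(\frac{2|K|}{S(K)}\Big)^\alpha,\qquad 0<\alpha<2,\]
with equality for disks. Both sides equal $1$ at $\alpha=0$, and comparing their derivatives there gives the result.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACMM}
L. Ambrosio, V. Caselles, S. Masnou and J.-M. Morel,
\emph{Connected components of sets of finite perimeter and applications to image processing},
J. Eur. Math. Soc. 3 (2001), 39--92.

\bibitem{BC}
F. M. Ba\^eta and X. Cai,
\emph{Chord Sobolev inequalities}, arXiv:2602.15160 (2026).

\bibitem{CG}
O. Chodosh and M. Gianocca,
\emph{No compromise in the liquid drop model}, arXiv:2608.11517 (2026).

\bibitem{CP}
R. Choksi and M. A. Peletier,
\emph{Small volume-fraction limit of the diblock copolymer problem: II. Diffuse-interface functional},
SIAM J. Math. Anal. 43 (2011), 739--763.

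\bibitem{Davy}
P. Davy,
\emph{Inequalities for moments of secant length},
Z. Wahrscheinlichkeitstheorie Verw. Geb. 68 (1984), 243--246.

\bibitem{FLZ}
S. Fan, G.-D. Li and J. Zhang,
\emph{Balls maximize fractional perimeter at fixed perimeter in $\R^3$}, arXiv:2612.14454 (2026).

\bibitem{FI}
R. L. Frank and P. Ivanisvili,
\emph{Sharp comparison between the perimeter and its fractional analogue in two dimensions}, arXiv:2609.14513 (2026).

\bibitem{FL}
R. L. Frank and E. H. Lieb,
\emph{A compactness lemma and its application to the existence of minimizers for the liquid drop model},
SIAM J. Math. Anal. 47 (2015), 4436--4450.

\bibitem{FN}
R. L. Frank and P. T. Nam,
\emph{Existence and nonexistence in the liquid drop model},
Calc. Var. Partial Differential Equations 60 (2021), Paper No. 223.

\bibitem{GZ}
Z. Gao and C. Zhang,
\emph{The sharp mass threshold for the three-dimensional Riesz liquid-drop model near the Coulomb exponent}, arXiv:2611.30329 (2026).

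\bibitem{He}
L. Heinrich,
\emph{Lower and upper bounds for chord power integrals of ellipsoids},
Appl. Math. Sci. 8 (2014), 8257--8269.

\bibitem{Ke}
A. M. Kellerer,
\emph{Considerations on the random traversal of convex bodies and solutions for general cylinders},
Radiat. Res. 47 (1971), 359--376.

\bibitem{KM}
H. Kn\"upfer and C. B. Muratov,
\emph{On an isoperimetric problem with a competing nonlocal term I: The planar case},
Comm. Pure Appl. Math. 66 (2013), 1129--1162.

\bibitem{LYYYZ}
X. Lin, D. Yang, S. Yang, W. Yuan and Y. Zhang,
\emph{A sharp planar fractional isoperimetric inequality}, arXiv:2609.19052 (2026).

\bibitem{Ma}
E. Makai,
\emph{Bounds for the principal frequency of a membrane and the torsional rigidity of a beam},
Acta Sci. Math. (Szeged) 20 (1959), 33--35.

\bibitem{MM}
L. Modica and S. Mortola,
\emph{Un esempio di $\Gamma^-$-convergenza},
Boll. Un. Mat. Ital. B (5) 14 (1977), 285--299.

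\bibitem{MZ}
C. B. Muratov and A. Zaleski,
\emph{On an isoperimetric problem with a competing non-local term: quantitative results},
Ann. Global Anal. Geom. 47 (2015), 63--80.

\bibitem{NIST}
F. W. J. Olver, D. W. Lozier, R. F. Boisvert and C. W. Clark (eds.),
\emph{NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.

\bibitem{G2}
\emph{On Gamow's liquid drop model in dimension two}, arXiv:2612.13277 (2026).

\bibitem{PW}
L. E. Payne and H. F. Weinberger,
\emph{Some isoperimetric inequalities for membrane frequencies and torsional rigidity},
J. Math. Anal. Appl. 2 (1961), 210--216.

\bibitem{Po}
G. P\'olya,
\emph{Two more inequalities between physical and geometrical quantities},
J. Indian Math. Soc. 24 (1960), 413--419.

\bibitem{Ren}
D. Ren,
\emph{Topics in integral geometry}, World Scientific, Singapore, 1994.

\bibitem{Sch}
R. Schneider,
\emph{Convex Bodies: the Brunn--Minkowski theory}, Second expanded ed., Cambridge University Press, 2014.

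\bibitem{SN}
B. Sz.-Nagy,
\emph{\"Uber Parallelmengen nichtkonvexer ebener Bereiche},
Acta Sci. Math. (Szeged) 20 (1959), 36--47.

\bibitem{Xu}
W. Xu,
\emph{Entropy of chord distribution of convex bodies},
Proc. Amer. Math. Soc. 147 (2019), 3131--3141.

\bibitem{Zh}
G. Zhang,
\emph{Isoperimetric inequalities for integral geometric invariants of random lines},
Acta Math. Sci. Ser. B (Engl. Ed.) 45 (2025), 189--199.

\end{thebibliography}

\end{document}
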